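# Critical FK planar maps converge to Liouville quantum gravity under circle packing and uniformization

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $q\in[0,4)$, the infinite critical Fortuin–Kasteleyn (FK) planar map, drawn by circle packing or by uniformization, converges to a Liouville quantum gravity (LQG) cone, and its exploration path converges to space-filling SLE. Simple random walk on the map converges to Brownian motion modulo time change, and the effective conductivity is exactly 1. The family includes uniform maps ($q=1$) and FK-Ising maps ($q=2$).

## 1. Introduction

Khezeli [Kh] showed that a unimodular triangulation need not have a stationary, or even point-stationary, circle packing. Unimodularity alone therefore says little about how a packing looks at large scales. For natural random maps there is a precise prediction: every discrete conformal embedding should converge to LQG [DS, Sh]. We prove this for the circle packing and the uniformization of infinite FK maps.

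### The model

Fix $q\in[0,4)$. Put $p=\sqrt q/(2+\sqrt q)$, and define $\gamma\in[\sqrt2,2)$ by $\sqrt q=-2\cos(\pi\gamma^2/4)$. Let $X=(X_i)_{i\in\mathbb Z}$ be i.i.d. letters $\mathsf a,\mathsf b,\mathsf A,\mathsf B,\mathsf F$ with probabilities $\frac14,\frac14,\frac{1-p}4,\frac{1-p}4,\frac p2$. Each $\mathsf A$ is matched to the most recent unmatched $\mathsf a$, each $\mathsf B$ to the most recent unmatched $\mathsf b$, and each $\mathsf F$ to the most recent unmatched $\mathsf a$ or $\mathsf b$. Almost surely every letter is matched.

Form a strip of triangles $\Delta_i$ in which consecutive triangles share a side, called a *rung*. The third side of $\Delta_i$ is on the left if $X_i$ is an $\mathsf a$ or is matched to one, and on the right otherwise. Glue the third sides of matched triangles, making each pair a unit square. This gives a Riemann surface $S$ homeomorphic to the plane.

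Left ends of rungs are *primal* vertices and right ends are *dual* vertices. The primal diagonals of the squares form a map $M$, and the dual diagonals form its dual $M^*$. By [Sh, Ch], $M$ is the local limit of finite maps weighted by the critical FK partition function. For $q=1$ it is the uniform infinite planar map, and $S$ is the uniform infinite quadrangulation.

Cut every square along both diagonals and take the barycentric subdivision. This gives a simple triangulation $T$. Let $\Phi:S\to\mathbb C$ be one of two orientation-preserving embeddings:

* the conformal uniformization of $S$;
* the piecewise affine map sending the vertices of $T$ to the centres of its circle packing [HS1].

Let $\Phi_n$ be $\Phi$ followed by the complex affine map that puts the barycentre of $\Delta_0$ at $0$ and that of $\Delta_n$ at $1$.

Let $h$ be a $\gamma$-quantum cone. Let $\eta$ be an independent whole-plane space-filling $\mathrm{SLE}_{16/\gamma^2}$, parametrized by LQG area, with $\eta(0)=0$.

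**Theorem.** *Let $q\in[0,4)$. One can couple $X$ with $(h,\eta)$ so that, for both choices of $\Phi$, the following limits hold in probability as $n\to\infty$.*

**(a)** *For every $K$,*
$$\sup_{|i|\le Kn}\ \sup_{x\in\Delta_i}\Big|\Phi_n(x)-\frac{\eta(i)}{\eta(n)}\Big|\to0 .$$

**(b)** *Draw $M$ by $\Phi_n$ and fix $r>0$. Uniformly over starting vertices in $B(0,r)$, the Prokhorov distance between the law, given $X$, of simple random walk on $M$ and the law of Brownian motion from the same point tends to $0$. Both are stopped on leaving $B(0,r)$ and viewed modulo time parametrization.*

**(c)** *In this drawing, for $r<r'$, the effective conductance of $M$ between $B(0,r)$ and $\mathbb C\setminus B(0,r')$ tends to $2\pi/\log(r'/r)$.*

The law of $t\mapsto\eta(nt)/\eta(n)$ does not depend on $n$. So (a) says that the embedded strip, and the measure giving mass $1/n$ to each triangle, converge jointly in law to space-filling SLE and LQG area. In particular there are no macroscopic circles.

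It also follows that $T$ has no stationary circle packing in the sense of [Kh]. The ergodic theorem would make the limit measure comparable to Lebesgue measure, whereas LQG area is singular.

### Earlier results and what is new

Sheffield [Sh] proved convergence of the walk encoding $M$. Duplantier, Miller and Sheffield [DMS] showed that its limit encodes $(h,\eta)$. Convergence under a discrete conformal embedding was proved for mated-CRT maps under the Tutte embedding [GMS1], and for uniform triangulations under the Cardy embedding [HSu].

In 2026, Holden [Ho] and Holden and Yu [HY] proved versions of (b) and (a) for spanning-tree-weighted maps, the case $q=0$. Their conventions differ slightly from ours, and they also treat finite maps. Their method needs a strong coupling for a walk with independent steps, and Holden notes that other maps require new ideas. For $q>0$ the steps are not independent. The recent preprint [P], whose text I have not seen, concerns circle packings of uniform simple triangulations, a different model.

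To my knowledge, (a), (b) and (c) are new for every $q\in(0,4)$. The proof uses no rate of convergence and no moment bound on degrees. We make no claim about finite maps, graph distances, or the time parametrization of the walk.

### Plan

The main task is to bound the moduli of macroscopic path families.

1. Outside a zero-dimensional set, the map is locally a function of one or two subwords. This gives conditional independence of disjoint regions (§3).
2. Normalize moduli by the largest size they have reached at any smaller scale. Then every point is surrounded by annuli of bounded normalized modulus (§4).
3. Infinitesimal quantities at Lebesgue-typical points are deterministic and isotropic (§5).
4. If the normalization diverged, planar duality and isotropy would block every direction at almost every point. This leads to a contradiction (§6).
5. Bounded moduli give Sobolev limits, and isotropy makes them holomorphic (§§7–8).

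The use of independence across annuli follows work on LQG metrics such as [GM]. That good annuli at some scales around each point suffice is an idea of Heinonen and Koskela [HK]. The choice of record scales is a blow-up argument in the style of Zalcman's lemma.

## 2. Preliminaries

Constants $C$ are deterministic and depend only on $q$. We write $\mathbb D$ for the unit disc, $|E|$ for area, and $A(z,r)=\{x:r<|x-z|<2r\}$.

### 2.1 Results used

**(A) The walk.** Let $W=(W^L,W^R)$ be the interpolated walk with $W(0)=0$ and the following steps: $(1,0)$ at an $\mathsf a$, $(-1,0)$ at its match, $(0,1)$ at a $\mathsf b$, and $(0,-1)$ at its match. Then $W^n(t)=n^{-1/2}W(nt)$ converges in law to a Brownian motion $Z=(L,R)$ with correlation $\sqrt q/2$ [Sh]. The number of $\mathsf F$'s in $X_1\cdots X_n$ that are matched outside this word is $o(\sqrt n)$ in probability [GMaS]. The walk of a finite word is defined by ignoring such $\mathsf F$'s.

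**(B) Mating of trees** [DMS, Theorems 1.9, 1.11 and §8]. Up to a constant factor, the left/right boundary length process of $\omega=(h,\eta)$ has the law of $Z$. It determines $\omega$, embedded as in (C), up to rotation. The curve $\eta$ is continuous, proper and onto, and each fixed point is a.s. visited once. Write $s\sim_L t$ if $L_s=L_t=\min_{[s,t]}L$, and define $\sim_R$ likewise. Then $\eta(s)=\eta(t)$ if and only if $s$ and $t$ are joined by a finite chain of these relations.

**(C) Scaling** [DMS, §4]. Put $Q=2/\gamma+\gamma/2>2$. For real $n>0$ let
$$r_n=\sup\{r:h_r(0)+Q\log r=\gamma^{-1}\log n\},$$
where $h_r(z)$ is the circle average. Embed the cone so that $r_1=1$. Then $h=h^0-\gamma\log|\cdot|$ on $\mathbb D$, where $h^0$ is a whole-plane Gaussian free field (GFF) with $h^0_1(0)=0$. The pair
$$\omega^n=(h^n,\eta^n)=\big(h(r_n\cdot)+Q\log r_n-\gamma^{-1}\log n,\ \eta(n\,\cdot)/r_n\big)$$
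has the law of $\omega$. Its boundary length process is $Z^n=n^{-1/2}Z(n\,\cdot)$.

**(D) Locality** [MS; DMS; GMS2, §2]. The unparametrized curve is constructed from a whole-plane GFF $g$, independent of $h$ and defined modulo a fixed period. The *local picture* in an open set $V$ is the collection of restrictions of $\eta$, and of the increments of $Z$, to the components of $\eta^{-1}(V)$, each taken up to time translation. It is a measurable function of $(h,g)|_V$: the field $g$ locally determines the curve and its boundary arcs, and $h$ locally determines their areas and lengths. This function commutes with similarities under the usual coordinate changes for $h$ and $g$.

**(E) Boundaries** [MS; GHS, §3]. Let $\tau_{u,x}=\inf\{s\ge u:L_s=L_u-x\}$. For fixed $u$, the curve $x\mapsto\eta(\tau_{u,x})$ is the left boundary of $\eta(-\infty,u]$, a whole-plane $\mathrm{SLE}_{\gamma^2}(2-\gamma^2)$. It can meet itself only after winding around its starting point, so it is locally injective on $(0,\infty)$. The same holds on the right.

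**(F) Circle packings** [HS2]. Let $P_k,P_k'$ be isomorphic, equally oriented packings of triangulated discs in bounded Jordan domains $D,D'$. Suppose the radii tend to $0$ uniformly, the boundary circles tend to $\partial D$ and $\partial D'$, and the induced piecewise affine maps converge locally uniformly to a homeomorphism $D\to D'$. Then this homeomorphism is conformal. No degree bound is needed.

### 2.2 Coupling and drawing

Independently for each block $\pm[2^j,2^{j+1})$, couple its letters with the increments of $Z$ on the block, with error $o(2^{j/2})$ in probability. By (A), $W^n-Z^n\to0$ locally uniformly in probability.

With probability $1/2$, exchange the two letter types and the two coordinates of $Z$. Then construct $\omega$ from $Z$ and an independent uniform rotation. The coupling now has the following **symmetry**: its law is invariant under exchanging $M$ with $M^*$ and reflecting $\omega$.

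Along any sequence $n\to\infty$, we may use a Skorokhod representation in which $(W^n,\omega^n)\to(Z,\omega)$ a.s. The law of $\omega^n$ is fixed. So, by Lusin's theorem, every measurable function of $\omega^n$ converges in probability to the same function of $\omega$. Passing to a subsequence, $\eta^n\to\eta$ uniformly in the spherical metric $d_{\rm sph}$.

**Lemma 1.** *In this representation there are a.s. orientation-preserving homeomorphisms $\psi_n:S\to\mathbb C$ with*
$$\sup_i\sup_{x\in\Delta_i}d_{\rm sph}(\psi_n(x),\eta(i/n))\to0.$$

*Proof.* Define $\pi:\mathbb R^2\to\mathbb C$ by $\pi(t,y)=\eta(t)$ when $-e^{-R_t}\le y\le e^{-L_t}$. Above this region put $\pi(t,y)=\eta(t')$, where $t'$ is the first time after $t$ with $L_{t'}=-\log y$. Below the region use $R$ in the same way.

The relations $\sim_L,\sim_R$ are closed, and $L,R$ are unbounded below in both time directions. Hence $\pi$ is continuous and proper. By (B) it is onto and has connected fibres.

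Define $\pi_n:\mathbb R^2\to S$ likewise from $W^n$, mapping the vertical segments of the middle region to the segments that sweep each triangle from one rung to the next. Its fibres are points or horizontal segments.

Limits of times identified by a coordinate of $W^n$ are identified by that coordinate of $Z$. Therefore, if $\xi_n\to\xi$ in $\mathbb R^2\cup\{\infty\}$ and $\pi_n(\xi_n)\in\Delta_{i_n}$, then $\eta(i_n/n)\to\pi(\xi)$. In particular the oscillation of $\eta(i/n)$ over the triangles containing any one point tends to $0$ uniformly.

Both maps extend to monotone surjections between spheres, so they are uniform limits of homeomorphisms fixing $\infty$ [Yo]. Take homeomorphisms $\pi'_n\to\pi$ and homeomorphisms $\pi_n''$ sufficiently close to $\pi_n$, and put $\psi_n=\pi_n'\circ(\pi_n'')^{-1}$. The orientations agree because both maps send the upper region to the left of the curve. ∎

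From now on $S$ is drawn in the plane by $\psi_n$. The mesh tends to $0$ on compact sets.

### 2.3 Networks and discrete holomorphic maps

A *network* is one of $S,T,M,M^*$. Its paths are rectifiable curves in $S$, or finite graph paths viewed as curves.

A *metric* $\rho$ is a nonnegative Borel function on $S$, on the vertices of $T$, or on the edges of $M$ or $M^*$. The $\rho$-length of a path is the integral or sum of $\rho$ along it. Let $\operatorname{mass}(\rho;E)$ be the integral of $\rho^2$ over $E$, or its sum over the vertices or edges meeting $E$. Integrals on $S$ use the flat structure of the squares.

The *modulus* of a path family is the infimal total mass of a metric giving every path length at least $1$. Modulus is subadditive. It does not increase when paths are removed or extended.

We use three kinds of *discrete holomorphic map* on parts of $S$.

* **Kind $S$:** conformal embeddings.
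* **Kind $T$:** embeddings that are affine on the faces of $T$ and send its vertices to the centres of a circle packing.
* **Kind $M$:** conjugate pairs $u+iu^*$. Here $u$ is a real function on primal vertices and $u^*$ is one on dual vertices. The increment of $u$ along an edge equals $u^*(\text{left})-u^*(\text{right})$. On a triangle we use the values at the ends of its first rung.

## 3. Charts

A *simple chart* $(t,a)$ is the interval $I_1=[t-a,t]$. A *left chart* $(t,a,b,x)$ consists of $I_1=[t-a,t]$ and $I_2=[\tau,\tau+b]$, where $\tau=\tau_{t,x}$. Right charts are defined by exchanging $L$ and $R$. The *type* $\theta$ of a chart is all its data except $t$. Let $\zeta$ denote the increments of $Z$ on its intervals.

A chart *covers* a compact set $E$ if $\eta^{-1}(E)$ lies in the interiors of its intervals. A simple chart *lies in* an open set $V$ if $\eta(I_1)\subset V$. A left chart *lies in* $V$ if $\eta(I_1)\subset V$, $\min_{I_1}L<L_t-x$, and for some $\tau'\in(t,\tau)$,
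$$\eta([\tau',\tau+b])\subset V,\qquad R_{\tau'}<\min_{I_2}R. \tag{1}$$

Call $z$ a *left double point* if it has exactly two preimages $\sigma<\tau$, if $L>L_\sigma=L_\tau$ on $(\sigma,\tau)$, and if $R$ takes values below $R_\tau$ arbitrarily shortly before $\tau$. Right double points are defined symmetrically.

**Lemma 2.** *(i) For fixed $u$ and $x>0$, the point $\eta(\tau_{u,x})$ is a.s. a left double point.*

*(ii) Almost surely, every annulus $V$ contains a compact set $\Sigma$ that separates its boundary circles and has the following property. Each $z\in\Sigma$ has a closed neighbourhood covered by all charts in some nonempty open set of parameters, and these charts lie in $V$.*

*Proof.* (i) Put $\tau=\tau_{u,x}$, and let $\sigma$ be the last time before $u$ at level $L_\tau$. Then $L$ exceeds this level on $(\sigma,\tau)$. It drops below it immediately before $\sigma$ and immediately after $\tau$.

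By the strong Markov property, $R$ drops below $R_\tau$ immediately after $\tau$. Seen backwards from $\tau$, $L-L_\tau$ starts as a three-dimensional Bessel process, and $R-R_\tau$ is a multiple of it plus an independent Brownian motion. By scaling and Blumenthal's law, $R$ also drops below $R_\tau$ immediately before $\tau$. Time reversal gives the same statements at $\sigma$. By (B), the only preimages are $\sigma$ and $\tau$.

(ii) Let $\mathcal N$ be the set of points that are neither visited once nor left or right double points. By (B), each lies on a boundary curve from (E) with $u$ rational. So $\mathcal N$ is covered by countably many arcs and points. By (i), it omits a dense subset of each arc. The countable sum theorem shows that $\mathcal N$ is zero-dimensional. The separation theorem then gives a compact separating set $\Sigma\subset V\setminus\mathcal N$ [En, Theorems 1.3.1 and 1.2.11].

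A point visited once is handled by short simple charts. Let $z$ be a left double point with preimages $\sigma<\tau_0$. Choose $\tau'$ just before $\tau_0$ with $R_{\tau'}<R_{\tau_0}$. Choose $b_0$ so small that $R>R_{\tau'}$ on $[\tau_0-b_0,\tau_0+b_0]$ and $\eta([\tau',\tau_0+b_0])\subset V$.

Let $I_1$ be a short interval around $\sigma$, and take $b\in(b_0/2,b_0)$. Take $L_t-x$ slightly above $L_\sigma$, so that $\tau_{t,x}\in(\tau_0-b_0/2,\tau_0)$. This chart and all nearby ones lie in $V$ and contain fixed neighbourhoods of $\sigma$ and $\tau_0$. Since $\eta$ is proper, they cover a fixed neighbourhood of $z$. ∎

By (i) and Fubini's theorem, the charts of rational type lying in $V$ can be read from the local picture in $V$, up to a null set of $t$. Indeed, $\tau$ is the only other visit to $\eta(\sigma)$, where $\sigma$ is the last time in $I_1$ at level $L_t-x$.

### Discrete charts

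At scale $n$, let $w_1$ be the $\lfloor na\rfloor$ letters ending at $t_n=\lfloor nt\rfloor$. For a left chart, let $\tau_n$ be the first later time at which $W^L$ has dropped by $\lfloor x\sqrt n\rfloor$. Let $w_2$ be the $\lfloor nb\rfloor$ letters after $\tau_n$. These are independent i.i.d. words, and $\tau_n/n\to\tau$.

Match letters within each word. Then match the $j$th remaining $\mathsf A$ of $w_2$ to the $(\lfloor x\sqrt n\rfloor+j)$th most recent remaining $\mathsf a$ of $w_1$, if it exists. Glue the resulting squares along the rungs between consecutive letters. The resulting complex $\mathcal K_n$ depends only on the words.

**Lemma 3.** *Suppose a chart lies in some open set and covers $E$. For large $n$, every square of $\mathcal K_n$ is a square of $S$, and the two complexes coincide in a fixed neighbourhood of $E$.*

*Proof.* For a left chart, (1) implies that $W^R$ stays above $\min_{[t_n,\tau_n]}W^R$ throughout $w_2$. So a $\mathsf b$ produced between $t_n$ and $\tau_n$ remains available throughout $w_2$. Every $\mathsf a$ available at time $\tau_n$ was produced by time $t_n$.

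Hence each $\mathsf F$ or $\mathsf B$ not matched within $w_2$ is matched to a $\mathsf b$ in the gap between the words. The matches between $w_1$ and $w_2$ are therefore exactly those used to build $\mathcal K_n$.

For any chart, Lemma 1 shows that all triangles near $E$, together with their matches and neighbours, belong to its words. ∎

### Observables and limit spaces

A *time set* is a finite union of closed rational subintervals of a chart's intervals, measured from their left endpoints. The *$J$-part* of $\mathcal K_n$ is the union of the squares having a triangle with rescaled time in $J$.

Fix a sequence $n\to\infty$ and numbers $\lambda_n\ge1$. For each rational type we record countably many *observables* in $[0,\infty]$:

* for each network and time sets $J,J',J''$, the modulus of the paths in the $J$-part joining the $J'$-part to the $J''$-part, divided by $\lambda_n$;
* for each kind, time set $J$ and rational step function $f:J\to\mathbb C$, the infimal uniform distance between $f$ and a discrete holomorphic map on the $J$-part. A triangle with time $s\in J$ is compared with $f(s)$.

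Pass to a subsequence along which, for each rational type, the rescaled walks of the words and the observables converge jointly in law to some $(\zeta,y)$. Fix a version $P_\theta(\zeta,dy)$ of the conditional law of $y$ given $\zeta$.

We will use countably many measurable functions of $(t,\omega,z)$ defined from these kernels. Fix a countable dense set of times $\mathcal T$ such that, for a.e. $(\omega,z)$, their infima and suprema over $\mathcal T$ equal their essential infima and suprema. By Fubini's theorem, almost every i.i.d. Gaussian sequence will do.

A *limit space* is a Skorokhod representation, along a further subsequence, in which the observables of all charts with rational type and $t\in\mathcal T$ also converge a.s.

**Lemma 4.** *Take finitely many such charts. Given $\omega$, and on the event that their intervals are disjoint, their limiting observables are independent with laws $P_\theta(\zeta,\cdot)$.*

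*Proof.* The intervals have the form $[\sigma_l,\sigma_l+b_l]$ with stopping times $\sigma_l$. There are finitely many possible orders, so it suffices to work on the event $D=\{\sigma_l+b_l<\sigma_{l+1}\text{ for all }l\}$.

Put $\sigma_1'=\sigma_1$ and $\sigma'_{l+1}=\max(\sigma_{l+1},\sigma_l'+b_l)$, and do the same for the discrete times. Define observables from the blocks starting at the modified times. On $D$ they equal the original observables for large $n$.

By the strong Markov property, these blocks and the word $X^0$ left after deleting them are independent i.i.d. words. Their rescaled walks converge to the increments $\zeta_l$ of $Z$ on the blocks, and to the path $Z^0$ obtained by deleting those increments. Here we use (A): deletion changes only the steps of $\mathsf F$'s matched outside their own segment, and there are $o(\sqrt n)$ of these in any time of order $n$.

In any subsequential limit, $Z^0$ and the pairs $(\zeta,y)$ of the different charts are therefore independent. The path $Z$ and the family $(Z^0,(\zeta_l)_l)$ determine each other. This proves the claim given $Z$, and the rotation in $\omega$ is independent of everything else. ∎

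The family of charts is countable, so Lemma 4 also holds for charts selected measurably from $\omega$.

## 4. Good annuli

For $\delta>0$, the *sites* of $A(z,r)$ are its points in $z+r\delta\mathbb Z^2$. Let $N$ be their number, and write $B_j(w)=B(w,j\delta r)$ for a site $w$.

A set of sites *blocks* if every curve joining the two boundary circles meets $B_1(w)$ for some $w$ in the set. A site $w$ is *accessible* if all charts in some nonempty open set of parameters lie in the annulus and cover $\overline{B_5(w)}$.

Let $A^*=A(1/2,1/16)$. A small $\varepsilon>0$, depending only on $\gamma$, will be fixed in Proposition 7. By Lemma 2 and compactness of $\Sigma$, we can fix a small $\delta$ so that the accessible sites of $A^*$ block with probability at least $1-\varepsilon$. Put $\varepsilon'=\varepsilon^2/N^2$.

For a site $w$ of $A^*$, consider the paths joining a triangle $\Delta_i$ with $\eta^n(i/n)\in B_2(w)$ to one with $\eta^n(i/n)\notin B_3(w)$. Sum their moduli over the four networks, and let $Y(n)$ be the maximum of this sum over $w$. In this section we assume that, along our sequence,
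$$\limsup_n\mathbb P[Y(mn)>\lambda_n]\le\varepsilon'\qquad\text{for every }m\in(0,1].\tag{2}$$

A *test* for a site $w$ is a chart of rational type that lies in the annulus and covers $\overline{B_5(w)}$, together with time sets $J',J''$ such that
$$\eta^{-1}(\overline{B_1(w)})\subset\operatorname{int}J',\qquad\eta(J')\subset B_2(w),$$
$$\eta^{-1}(\partial B_4(w))\subset\operatorname{int}J'',\qquad\eta(J'')\cap\overline{B_3(w)}=\emptyset.$$
Its *value* is the sum, over the four networks, of the limiting observables for paths from $J'$ to $J''$. Its *risk* is the $P_\theta(\zeta,\cdot)$-probability that the value exceeds $1$.

Let $\beta(w)$ be the infimum of the risks of all tests, essential in $t$, with $\inf\emptyset=\infty$. It is finite at accessible sites. Call the annulus *nice* if the sites with $\beta(w)\le\varepsilon/N$ block. Niceness is one fixed measurable property of the local picture in the annulus, once the annulus is moved to $A(0,1)$.

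**Lemma 5.** *For every $m\in(0,1]$, the annulus $r_mA^*$ is nice with probability at least $1-2\varepsilon$.*

*Proof.* Accessibility is invariant under rescaling time. By (C), the accessible sites block with probability at least $1-\varepsilon$.

The claim concerns only $\omega$ and the kernels, so we may choose $\mathcal T$ to suit this $m$. When $\beta(w)<\infty$, select a test with $t\in\mathcal T$ measurably from $\omega$. By Lemmas 1 and 3, its value is at most $\liminf Y(mn)/\lambda_n$. Lemma 4 and (2) give
$$\mathbb E[\beta(w);\ \beta(w)<\infty]\le\varepsilon'.$$
Hence $\mathbb P[\varepsilon/N<\beta(w)<\infty]\le\varepsilon/N$. Sum over the sites. ∎

Put $c(z,r)=h^0_{4r}(z)+Q\log r-\gamma\log|z|$.

**Lemma 6.** *Let $z\in\mathbb D\setminus\{0\}$, and let $I$ be a finite set of integers $k$ with $4^{-k}\le\min(|z|,1-|z|)/8$. Let $\mathcal E_k$ be the event that $c(z,4^{-k})\le0$ and $A(z,4^{-k})$ is not nice. Then*
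$$\mathbb P\Big[\bigcap_{k\in I}\mathcal E_k\Big]\le(C_0\varepsilon^{1/8})^{\#I},$$
*where $C_0$ depends only on $\gamma$, and not on $\varepsilon$ or $\delta$.*

*Proof.* *One scale.* Moved to $A(0,1)$, the fields in $A(z,r)$ become
$$(\hat h+c(z,r)+f,\ \hat g+c').$$
Here $\hat h,\hat g$ are independent GFFs with mean zero on $\partial B(0,4)$, $f(x)=-\gamma\log|1+rx/z|$, and $c'$ lies in a bounded interval. Inside $B(0,4)$, the pair $(\hat h,\hat g)$ is independent of the two constants.

Let $\varphi(c,c',f)$ be the probability of not being nice for given constants and $f$. The annulus $r_mA^*$ has the same description, with first constant equal in law to $c(1/2,1/16)+\gamma^{-1}\log m$. By Lemma 5, within distance $1$ of every $c\le0$ there is a $c_1$ with $\varphi(c_1,c_1',f^*)\le C\varepsilon$ for some $c_1'$. Here $f^*$ is the function belonging to $A^*$.

Passing from $(c_1,c_1',f^*)$ to $(c,c',f)$ on the annulus is a Cameron–Martin shift of bounded norm. By Cauchy–Schwarz,
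$$\varphi(c,c',f)\le C\varepsilon^{1/2}\qquad(c\le0).\tag{3}$$

*Many scales.* Around $z$, split $h^0$ and $g$ into their circle averages and their lateral parts. These are independent. In logarithmic radius, the Fourier modes of the lateral parts are independent stationary Ornstein–Uhlenbeck processes with rates at least $1$. By Nelson's hypercontractivity theorem [Ne], their joint semigroup contracts $L^2$ into $L^4$ at times $\ge\log2$.

Let $F_1,\dots,F_l\ge0$ be functions of this process on successive intervals separated by gaps of at least $\log 2$. Let $G_j$ be the conditional expectation of $F_j\cdots F_l$ given the state at the start of the $j$th interval. The Markov property, Hölder's inequality and hypercontractivity give $\|G_j\|_2\le\|F_j\|_4\|G_{j+1}\|_2$. Thus $\mathbb E\prod F_j\le\prod\|F_j\|_4$.

Our annuli are separated by such gaps. Writing $p_k$ for the probability of $\mathcal E_k$ given the circle averages, we obtain $\mathbb P[\bigcap\mathcal E_k]\le\mathbb E\prod p_k^{1/4}$.

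The variable $p_k$ depends only on the circle averages at radii in $[4^{-k},4^{1-k}]$. By (3), its conditional mean given those at radii $\ge4^{1-k}$ is at most $C\varepsilon^{1/2}$. Successive conditioning and Jensen's inequality finish the proof. ∎

Let $\operatorname{cap}_n(A)$ be the sum, over the four networks, of the moduli of paths meeting both boundary circles of $A$. Call $A$ *good* if $\limsup\operatorname{cap}_n(A)/\lambda_n\le N$.

**Proposition 7.** *Assume (2). In the limit space, a.s. every point of $\mathbb D\setminus\{0\}$ lies in $B(z,r/5)$ for arbitrarily small good annuli $A(z,r)$.*

*Proof.* In a nice annulus, select a test of risk at most $2\varepsilon/N$ at each site with $\beta(w)\le\varepsilon/N$. If all their values are at most $1$, the annulus is good by Lemma 3 and subadditivity.

Charts lying in disjoint annuli have disjoint intervals. Take a union bound over one failing site per annulus and apply Lemma 4. Given $\omega$, the probability that $l$ specified disjoint nice annuli all fail to be good is then at most $(2\varepsilon)^l$.

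Fix a compact set in $\mathbb D\setminus\{0\}$. On it, $\limsup_{r\to0}\sup_z h^0_r(z)/\log(1/r)\le2$ a.s. [HMP]. Since $Q>2$, we have $c(z,r)\le0$ there for all small $r$.

For large $K$, consider the $O(256^K)$ points $z$ of $\frac1{10}4^{-2K}\mathbb Z^2$ in this set, and the annuli $A(z,4^{-k})$ with $K<k\le2K$. For one $z$, the probability that all these annuli have $c\le0$ and none is good is at most
$$2^K\big[(C_0\varepsilon^{1/8})^{K/2}+(2\varepsilon)^{K/2}\big].$$
Fix $\varepsilon$ so that this is $O(1000^{-K})$. The Borel–Cantelli lemma proves the claim. ∎

**Lemma 8.** *Assume (2). Almost surely, for every compact $E\subset\mathbb D\setminus\{0\}$, every $s>0$ and all large $n$, each network has a metric $\rho$ such that:*

* *every path in $E$ of diameter at least $s$ has $\rho$-length at least its diameter;*
* *$\operatorname{mass}(\rho;U)\le C\lambda_n|U^s|$ for every Borel set $U$, where $U^s$ is its $s$-neighbourhood.*

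*Proof.* By Proposition 7, compactness and Vitali's lemma, there are finitely many good annuli $A(z_j,r_j)$ with $r_j\le s/10$ such that the discs $B(z_j,r_j/5)$ are disjoint and the discs $B(z_j,r_j)$ cover $E$.

Choose metrics $\rho_j$, supported in $B(z_j,3r_j)$ and of mass at most $2N\lambda_n$, that give length at least $1$ to the crossings of these annuli. Put $\rho=18\max_jr_j\rho_j$. The mass bound follows from $\rho^2\le18^2\sum r_j^2\rho_j^2$ and disjointness of the small discs.

Let a path in $E$ have diameter $d\ge s$. Project it onto a line so that its image has length $d$. The projections of $B(z_j,3r_j)$, over those $j$ for which the path meets $B(z_j,r_j)$, cover this image. Choose a disjoint subfamily of these projections with $\sum6r_j\ge d/3$. The path contains a crossing of each chosen annulus inside $B(z_j,3r_j)$, and these crossings are disjoint. Its length is therefore at least $18\sum r_j\ge d$. ∎

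## 5. A zero–one law

Let $e$ range over the roots of unity. In a limit space, a *germ variable* is a family $G_e(z)\in[0,1]$ for which there are Borel functions $\Psi_a$ with
$$G_e(z)=\Psi_a\big(y,\ e^{-1}(\eta(t+\cdot)|_{[-a,0]}-z)\big).$$
This is required for every simple chart $(t,a)$ covering $z$ with $t\in\mathcal T$ and $a$ rational, where $y$ denotes the chart's observables. By (B), such charts exist for a.e. $z$.

**Lemma 9.** *For each germ variable there is a deterministic constant that a.s. equals $G_e(z)$ for all $e$ and a.e. $z\in\mathbb D$.*

*Proof.* Let $\bar G_e(z)=\mathbb E[G_e(z)\mid\omega]$. Two distinct fixed points are a.s. covered by disjoint simple charts. By Lemma 4, $G_e(z)$ and $G_e(z')$ are independent given $\omega$. So $\int_U(G_e-\bar G_e)$ has second moment zero for every disc $U$. Hence $G_e=\bar G_e$ almost everywhere.

Again by Lemma 4, $\bar G_e(z)$ is the integral of $\Psi_a$ against $P_a(\zeta,dy)$, for any of these charts covering $z$. By the choice of $\mathcal T$, it also equals the essential supremum of these integrals over the simple charts that cover $z$ and lie in $B(z,r)$, for every rational $r$.

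Let $r\to0$ and use (D). Then $\bar G_e(z)$ is one fixed function of the germ at $0$ of the fields in the coordinates $x\mapsto z+ex$. On a small disc, the law of these fields is equivalent to that of two independent zero-boundary GFFs on a larger disc, whatever $z\ne0$ and $e$ are.

The germ $\sigma$-field of that law is trivial. Indeed, its events are invariant under adding smooth functions that vanish near $0$, and these functions are dense in the Cameron–Martin space. So the function is a.s. constant, with the same constant for all $z$ and $e$. ∎

## 6. The moduli are bounded

**Proposition 10.** *There is a constant $\Lambda$ such that $\mathbb P[Y(n)>\Lambda]\le\varepsilon'$ for all large real $n$.*

*Proof.* Let $\lambda(n)$ be the least $\lambda\ge1$ with $\mathbb P[Y(n)>\lambda]\le\varepsilon'$. By Lemma 1, $\mathbb P[Y(n)=\infty]\le\varepsilon'/2$ for $n\ge n_0$. For $n$ in a bounded range, $Y(n)$ a.s. takes only finitely many values. Thus $\lambda$ is locally bounded on $[n_0,\infty)$.

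Suppose $\lambda$ is unbounded. Put $\lambda_n=\sup_{[n_0,n]}\lambda$, and choose a sequence with $\lambda(n)\ge\lambda_n/2\to\infty$. Along it, (2) holds and
$$\mathbb P[Y(n)>\lambda_n/3]>\varepsilon'.\tag{4}$$
Work in a limit space for this sequence. We show that $Y(n)/\lambda_n\to0$ a.s., which contradicts (4).

*Step 1: every direction is blocked.* For a given network, call a triple $(U,U',U'')$ of finite unions of rational discs *null* if the paths in $U$ from $U'$ to $U''$ have modulus $o(\lambda_n)$. Let
$$\Pi(z,r,e)=z+re([-2,2]\times[-1,1]).$$
Call this rectangle *cracked* if, for some null triple, it lies in $U$ and its short sides lie in $U'$ and $U''$.

Suppose a simple chart covers the rectangle. By Lemmas 1 and 3 and monotonicity, the rectangle is cracked exactly when the limiting observable vanishes for some time sets $J,J',J''$ whose interiors contain the preimages of the rectangle and of its two short sides. Therefore
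$$G_e(z)=\mathbf 1\{\Pi(z,2^{-k},e)\text{ is cracked for infinitely many }k\}$$
is a germ variable. By Lemma 9 it is a constant, one for each network.

Regard $S$ and $T$ as their own duals. Consider the lengthwise crossings of a small neighbourhood of $\Pi(z,r,e)$ in a network, and those of a small neighbourhood of $\Pi(z,r,ie)$ in its dual. The product of their moduli is at most $1$.

For $S$ this is conformal duality in a quadrilateral. For the graphs, every path of the first family $\Gamma$ shares a vertex, or a dual pair of edges, with every path of the second. By the minimax theorem,
$$\frac1{\operatorname{mod}\Gamma}=\min\sum_x\mathbb P[x\in\alpha]^2,$$
where the minimum is over random simple paths $\alpha\in\Gamma$. The metric $x\mapsto\mathbb P[x\in\alpha]$ gives every path of the second family length at least $1$, which proves the bound.

Since $\lambda_n\to\infty$ and the observables converge, one of the two rectangles is cracked. So the constants of a network and of its dual sum to at least $1$. The constants of $M$ and $M^*$ agree by symmetry. Hence all four constants equal $1$.

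*Step 2: all moduli are $o(\lambda_n)$.* Fix a typical outcome, a network, a compact $E\subset\mathbb D\setminus\{0\}$ and $d>0$. Suppose the paths in $E$ of diameter at least $d$ have modulus at least $4c\lambda_n$ infinitely often, for some $c>0$.

Let $O$ be an open set of small area containing all points of $E$ at which some $G_e$ is undefined or differs from $1$. Put $O_j=\{x:B(x,2/j)\subset O\}$. Let $\rho$ be the metric of Lemma 8 with $s=1/j$.

If $\ell$ is large and $|O|$ is small, then for each $j$ and all large $n$, each of the following families of paths in $E$ has modulus at most $c\lambda_n$:

* paths of $\rho$-length greater than $\ell$;
* paths of $\rho\mathbf 1_{O_j}$-length greater than $d/10$;
* paths with a subpath in one of the first $j$ null families.

So there are $n_j\to\infty$, as large as we wish, and paths $\alpha_j\subset E$ of diameter at least $d$ that belong to none of these families.

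Cut $\alpha_j$ each time it has moved distance $1/j$ from the previous cut. Each complete piece has $\rho$-length at least its displacement, and each vertex visit is counted in at most two pieces. The polygons through the cuts thus have length at most $2\ell+o(1)$.

After reparametrization, a subsequence of $\alpha_j$ converges uniformly to a rectifiable curve $\alpha$ of diameter at least $d$. By lower semicontinuity, the length of $\alpha$ in $O$ is at most $d/5$.

Parametrized by arc length, $\alpha$ therefore has a unit derivative at some point $z\notin O$. Choose $e$ close to this derivative. Then $\alpha$ crosses $\Pi(z,r,e)$ lengthwise for all small $r$, and one of these rectangles is cracked. So, for all large $j$, the path $\alpha_j$ has a subpath in one fixed null family. This is a contradiction.

Every path in the definition of $Y(n)$ contains a path of the sort just considered, for fixed $E$ and $d$. Hence $Y(n)/\lambda_n\to0$. ∎

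## 7. Limits of discrete holomorphic maps

From now on $\lambda_n=\Lambda$, so (2) holds along every sequence. We apply the preceding sections simultaneously to the sequences $Kn$, for $K=1,2,\dots$. By (C), their conclusions hold in the discs $r_K\mathbb D$, which exhaust the plane.

Thus every sequence has a subsequence with a limit space in which, by Lemma 8, a.s.
$$\limsup_n\operatorname{mod}\{\text{paths in }E\text{ of diameter}\ge d\}\le C|E|/d^2\tag{5}$$
for all networks, all compact $E\subset\mathbb C\setminus\{0\}$ and all $d>0$. All annuli below have closures avoiding $0$. Annuli centred at $0$ are allowed.

**Lemma 11.** *Fix $A=A(z,r)$. For large $n$ and every metric $\rho'$ on a network, that network has a simple cycle in $A$ surrounding $B(z,r)$ whose $\rho'$-length is at most $C\operatorname{mass}(\rho';A)^{1/2}$.*

*Proof.* By (5), the dual network has a metric $\rho$, supported well inside $A$ and of mass at most $C$, that gives length at least $1$ to the crossings of the middle third of $A$. For $S$, the claim is now the duality of extremal lengths in a ring domain.

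For a graph, let $D$ be the $\rho$-distance from the inner side of the middle third, and let $t\in(0,1)$. The edges across which $D$ passes the level $t$ form a cutset, so their duals contain a surrounding cycle. For $T$, use instead the vertices with $D(v)-\rho(v)<t\le D(v)$. They form a cutset, which contains a surrounding cycle because $T$ is a triangulation.

The average over $t$ of the $\rho'$-length of this cycle is at most $\sum\rho\rho'$. Apply Cauchy–Schwarz. ∎

Write $\mathcal E(u;U)=\operatorname{mass}(|du|;U)$ for the Dirichlet energy on $M$ or $M^*$. Truncating the distance $D$ gives a cutoff $\phi$ with energy at most $C$, equal to $1$ on $B(z,r)$ and to $0$ outside $B(z,2r)$. If $u$ is harmonic in $B(z,3r)$, then for large $n$
$$\mathcal E(u;B(z,r/2))\le C\operatorname{osc}(u;B(z,3r))^2,\qquad\operatorname{osc}(u;B(z,r))^2\le C\,\mathcal E(u;A(z,r)).\tag{6}$$
The first bound is Caccioppoli's inequality, obtained by testing harmonicity against $\phi^2(u-\text{const})$. The second follows from Lemma 11 and the maximum principle.

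**Proposition 12.** *Almost surely, the following holds for a.e. $z$. Suppose discrete holomorphic maps of one kind converge uniformly near $z$, along some subsequence, to a map $F$ that is differentiable at $z$. For kinds $S$ and $T$, suppose also that $\det DF(z)>0$. Then $DF(z)$ is complex linear.*

*Proof.* As above, it suffices to treat $z\in\mathbb D$. Fix the kind, a real linear map $H$ and $r>0$. Let $d_n(s)$ be the infimal uniform distance on $B(z,r+s)$ between $H(\cdot-z)$ and a discrete holomorphic map.

Suppose a simple chart covers $\overline{B(z,r)}$. Restricting maps between discs and $J$-parts, using Lemmas 1 and 3, gives
$$\lim_{s\downarrow0}\liminf_nd_n(s)=\lim_{s\downarrow0}\limsup_nd_n(s)=\inf_{J,f}\Big(y(J,f)+\sup_J|f-H(\eta-z)|\Big).$$
Here $y(J,f)$ is the limiting distance observable, and $J$ ranges over time sets whose interiors contain $\eta^{-1}(\overline{B(z,r)})$. Call the common value $d(z,r,H)$.

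Then $\min(1,\limsup_k2^kd(z,2^{-k},H\circ e^{-1}))$ is a germ variable, and it is Lipschitz in $H$. Apply Lemma 9 to a countable dense set of $H$. We obtain a deterministic set $\mathcal D$, invariant under precomposition with rotations, such that for a.e. $z$
$$\mathcal D=\{H:d(z,2^{-k},H)=o(2^{-k})\}.$$
Clearly $DF(z)\in\mathcal D$.

Let $H\in\mathcal D$ and put $H'(x)=H(ix)$, so that $H'\in\mathcal D$. Blow up at a typical point along a diagonal sequence. This gives complexes covering $\mathbb D$, with mesh tending to $0$, each carrying two discrete holomorphic maps that converge uniformly to $H$ and $H'$. Lemma 11 and (6) are scale invariant, so we may retain them along this sequence.

*Kinds $S$ and $T$.* Suppose $\det H>0$. The transition maps between the two embeddings converge to $H'H^{-1}$. This limit is conformal. For kind $S$ this is Weierstrass's theorem. For kind $T$ it is (F), applied to triangulated discs exhausting $\mathbb D/2$.

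Since $(H'H^{-1})^2=-1$ and $\det H>0$, the map $H'H^{-1}$ is multiplication by $i$. So $H$ is complex linear.

*Kind $M$.* Here $\mathcal D$ is a real vector space. Suppose $H\neq0$, and write $H=U+iU^*$ and $H'=V+iV^*$. Let $u+iu^*$ and $v+iv^*$ be their approximations.

Conjugate functions are harmonic and have the same energy. By (6), the energies are locally bounded, the energy of $u$ near the centre is bounded below, and $U^*\ne0$. Hence $U^*$ and $V^*$ are linearly independent.

Lemma 11 gives counterclockwise dual cycles around a fixed small disc, along which $|du^*|+|dv^*|$ has bounded sum. In the coordinates $(U^*,V^*)$, we see that a subsequence converges to a closed rectifiable curve. Its winding number is $0$ or $1$, and is $1$ on the small disc, so it encloses positive signed area.

By Green's formula, the sum of $du\,dv$ inside a cycle equals the sum of $u\,dv^*$ along it, with $u$ evaluated at the inner end of each crossed edge. The integrands converge uniformly and the integrators have bounded variation. In the limit,
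$$\oint U\,dU^*>0,\qquad\oint U\,dV^*=\oint V\,dU^*.$$

View gradients as complex numbers. The first relation says that $\nabla U^*=\kappa\nabla U$ with $\nabla U\neq0$ and $\operatorname{Im}\kappa>0$. The second says that $\operatorname{Re}\kappa=0$. Write $\kappa=is$ with $s>0$.

Every nonzero element of $\mathcal D$ is thus invertible, so $\dim\mathcal D\le2$. Therefore $\mathcal D$ consists exactly of the maps with $\nabla U^*=is\nabla U$, and it contains $x+iy\mapsto x+isy$. The symmetry of §2.2 shows that it also contains $x+iy\mapsto-sy+ix$. This forces $s^2=1$, so $H$ is complex linear. ∎

**Lemma 13.** *Let $F$ be continuous and $\nu$ a locally finite measure on an open set. Suppose $\operatorname{osc}(F;B(z,r))^2\le C\nu(B(z,4r))$ whenever $\overline{B(z,4r)}$ lies in the set. Then $F\in W^{1,2}_{\rm loc}$, and $F$ is differentiable almost everywhere.*

*Proof.* The mollification of $F$ at scale $r$ has squared gradient at most $Cr^{-2}\nu(B(z,4r))$ at $z$. By Fubini's theorem these gradients are locally bounded in $L^2$. Also $\limsup_{r\to0}\operatorname{osc}(F;B(z,r))/r<\infty$ for a.e. $z$, so Stepanov's theorem applies. ∎

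## 8. Proof of the Theorem

Every sequence has a subsequence with a limit space as in §7. It suffices to prove almost sure convergence there.

### Part (a)

Put $F_n=\eta^n(1)\,\Phi_n\circ\psi_n^{-1}$. We show that $F_n$ tends to the identity locally uniformly. With Lemma 1 this gives (a).

*Compactness.* Let $\rho'$ be the spherical derivative of the embedding for kind $S$, or the spherical diameter of each circle for kind $T$. Its total mass is at most $C$.

Among $k$ small disjoint annuli around any point, one has mass at most $C/k$. By Lemma 11 it contains a cycle whose image has spherical diameter at most $Ck^{-1/2}$. The outside of this image contains $\infty$ and at least one of $0$ and $\eta^n(1)$. So the inside is the small side.

Thus the maps $F_n$ are asymptotically equicontinuous into the sphere. Let $F$ be a subsequential limit. It fixes $0$ and $\eta(1)\ne0$.

*Identification.* On $\{F\ne\infty\}\setminus\{0\}$, repeat the argument with Euclidean derivatives or diameters. Each circle lies in the image of the star of its vertex, so in both cases
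$$\operatorname{osc}(F_n;B(z,r))^2\le C|F_n(B(z,3r))|.\tag{7}$$
Lemma 13 applies to $F$, with $\nu$ a weak limit of the measures $|F_n(\cdot)|$.

By (7), we also have $\operatorname{osc}(F;B(z,r))^2\le C|F(\overline{B(z,3r)})|$. So $\|DF\|^2\le C|\det DF|$ at points of differentiability. The determinant is nonnegative because each $F_n$ preserves orientation. By Proposition 12, $\bar\partial F=0$ almost everywhere.

Weyl's lemma shows that $F$ is holomorphic on $\{F\ne\infty\}\setminus\{0\}$. The origin is removable, and Radó's theorem applied to $1/F$ shows that $F$ is meromorphic on $\mathbb C$.

Since $F$ is a nonconstant limit of embeddings that omit $\infty$, the argument principle shows that it is injective and omits $\infty$. Hence $F$ is affine. It fixes two points, so it is the identity.

### Harmonic functions

By (a), it remains to prove (b) and (c) for arbitrary discs in the drawing $\psi_n$.

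Let $u_n$ be uniformly bounded and harmonic on $M$ in a disc. On smaller discs it has a conjugate $u_n^*$, which we normalize at one point. By (6), the energies are locally bounded. The second bound in (6), applied to many disjoint annuli, shows that $u_n$ and $u_n^*$ are asymptotically equicontinuous.

Lemma 13 applies away from $0$ to any subsequential limit, with $\nu$ a limit of the energy measures. Proposition 12, Weyl's lemma and removability of the origin give:

**(∗)** *The maps $u_n+iu_n^*$ are precompact for local uniform convergence, and every limit is holomorphic.*

### Part (b)

Let discs $U_n$ converge to a disc $U$, let $f\ge0$ be continuous, and let $s>0$. Take finitely many cutoffs $\phi_j$ on small discs centred at points $z_j$, such that the sets where they equal $1$ cover a neighbourhood of $\overline U$. Then $f_n=\max_jf(z_j)\phi_j$ is within $s$ of $f$ near $\overline U$, and its energy is bounded in $n$.

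Let $u_n$ be harmonic in $U_n$ and equal to $f_n$ outside. Its energy is at most that of $f_n$.

Fix $y\in\partial U$. Applied to many disjoint annuli, Lemma 11 gives a small cycle around a fixed neighbourhood of $y$ on which $u_n$ oscillates by at most $s$. This cycle has a vertex outside $U_n$. By the maximum principle, $|u_n-f(y)|\le3s$ near $y$ for large $n$.

By (∗), every limit of $u_n$ is harmonic in $U$. It is therefore within $3s$ of the Poisson integral of $f$. Letting $s\to0$, the exit law of the walk from $U_n$ converges to harmonic measure whenever the starting points converge in $U$.

Now observe the walk at its successive exits from discs of radius $s$, each centred at the previously observed position. This chain converges to the corresponding chain for Brownian motion. Both paths stay within $s+o(1)$ of their chains. Letting $s\to0$ gives convergence modulo time parametrization.

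Brownian motion leaves a closed disc immediately after hitting its boundary, so the stopped curves converge too. The convergent sequence of starting points was arbitrary, which gives uniformity.

### Part (c)

The equilibrium potential $u_n$ of the annulus is a hitting probability. By (b), it converges locally uniformly in the annulus to the continuum potential.

The effective conductance is the flux of $u_n$, which is the period of $u_n^*$ around the annulus. Apply (∗) on a finite chain of discs around the annulus. The period converges to that of the harmonic conjugate of the continuum potential, namely $2\pi/\log(r'/r)$. ∎
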